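\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\bfi}{\bfseries\itshape}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\lo}[1]{\|#1\|_{\rm lo}}
\newcommand{\qed}{\hfill$\Box$}
\numberwithin{equation}{section}

\begin{document}

\title{Finite time vortex collapse\\ in 3D and 2D Lagrangian mean fluid motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Holm's ideal Lagrangian mean motion equations form singularities
from smooth, finite energy data, in $\R^3$ and in periodic domains of two and
three dimensions. A vortex core collapses self-similarly while the fluctuation
covariance stays bounded and uniformly positive definite. For each $q>2$ there
is such a solution whose velocity gradient diverges in $L^q$. Hence the $L^2$
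control supplied by the dynamical Helmholtz operator is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

We ask how much regularity a mean flow gains from the fluctuations it carries.
Holm~\cite{Holm} averaged Hamilton's principle over displacement fluctuations
frozen into the flow. He found that the transport velocity is obtained from the
momentum by inverting a Helmholtz operator built on the fluctuation covariance.
The conserved energy then bounds the velocity gradient in $L^2$ for as long as
the covariance is uniformly positive definite. We show that this bound is the
limit of the smoothing, and that smooth solutions of the model can break down.

\subsection{Lagrangian mean equations}

Write $C=\langle\xi\xi\rangle$ for the covariance and
$(\nabla u)_{kl}=\partial_lu^k$. The {\bfi ideal Lagrangian mean motion (LMM)
equations} of~\cite{Holm} are
\begin{equation}\label{LMM}
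\boxed{\begin{aligned}
&(\partial_t+u\cdot\nabla)v+\nabla p=0,\qquad
v=u-\partial_k(C^{kl}\partial_lu),\qquad \dv u=0,\\
&(\partial_t+u\cdot\nabla)C=(\nabla u)\,C+C\,(\nabla u)^T .
\end{aligned}}
\end{equation}
They conserve the energy
\begin{equation}\label{energy}
E=\frac12\int\big(|u|^2+C^{kl}\,\partial_ku\cdot\partial_lu\big)\,d^3x .
\end{equation}
The domain $\Omega$ will be $\R^3$ or $\T^3=(\R/2\pi\mathbb Z)^3$. Given a
length $\alpha>0$, we call a solution {\bfi smooth} if $u$, $C-\alpha^2I$ and
$\nabla p$ are $C^1$ in time with values in every Sobolev space $H^n(\Omega)$.

\subsection{Finite time collapse}

\paragraph{Theorem.}
{\it Let $\Omega$ be $\R^3$ or $\T^3$, let $\alpha>0$, and let
$\frac34<\mu_0<1$. There exist $\mu\in(\mu_0,1)$, a finite time $T>0$, and
smooth data $(u_0,C_0)$, with $u_0$ and $C_0-\alpha^2I$ compactly supported,
for which (\ref{LMM}) has a unique smooth solution on $[0,T)$ with the following
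properties. Put $\ell=(\mu(T-t))^{1/\mu}$.
\begin{enumerate}
\item[(i)] The covariance is positive definite, and $u$, $C$ and $C^{-1}$ are
bounded on $\Omega\times[0,T)$.
\item[(ii)] As $t\to T$, for $2\le q<\infty$ and $0<\gamma<1$,
\[
\|\nabla u\|_{L^\infty}\asymp\frac1{T-t},\qquad
\|\nabla u\|_{L^q}\gtrsim\ell^{\,2/q-\mu},\qquad
\|u\|_{C^{0,\gamma}}\gtrsim\ell^{\,1-\mu-\gamma}.
\]
\item[(iii)] In $\R^3$ the flow is an axisymmetric vortex ring without swirl. In
$\T^3$ it is horizontal and independent of $x_3$. In a cross section there is a
moving center $x_c(t)$ such that
\begin{equation}\label{limit}
\ell^{\,\mu-1}\big[u(x_c+\ell y,t)-u(x_c,t)\big]\longrightarrow
w(\log|y|)\,y^\perp\quad\hbox{in }C^1_{\rm loc}(\R^2),
\end{equation}
where $w$ is the positive decreasing profile of Proposition 3.
\end{enumerate}}

The theorem has four consequences for the model.
\begin{enumerate}
\item The {\bfi energy bound is optimal}. By (i) and (\ref{energy}), $u$ stays
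bounded in $H^1$. Given $\epsilon\in(0,1)$, taking $\mu_0$ near $1$ makes its
norms in $W^{1,2+\epsilon}$, $H^{1+\epsilon}$ and $C^{0,\epsilon}$ all diverge.
\item Collapse occurs in {\bfi two dimensions}, because the horizontal
components of the solution on $\T^3$ solve (\ref{LMM}) on $\T^2$. The 2D Euler
equations are globally regular, so here the fluctuation terms cause the
singularity.
\item Collapse occurs for {\bfi arbitrarily small initial velocity}, because
$(\lambda u(x,\lambda t),C(x,\lambda t))$ is again a solution.
\item Uniform {\bfi rotation} about the vertical does not prevent it. The
velocity on $\T^3$ is planar and has zero mean, so its Coriolis force is a
periodic gradient.
\end{enumerate}

\paragraph{Background.}
For a constant isotropic covariance, the related Euler-$\alpha$ equations are
globally well posed in the plane~\cite{OS}, and the Navier--Stokes-$\alpha$
equations are globally regular on $\T^3$~\cite{FHT}. For an advected covariance
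the general results we know are local in time. Marsden and Shkoller~\cite{MS}
derived anisotropic averaged Euler equations closely related to (\ref{LMM}) and
proved local well-posedness, and Peirce~\cite{Peirce} treated a viscous version.
To our knowledge, global regularity for (\ref{LMM}) with positive definite
covariance had not been decided in two or three dimensions.

When $C\equiv0$, system (\ref{LMM}) is Euler's system. Its breakdown from smooth
3D data was obtained in 2026 by OpenAI (see the exposition~\cite{Zheng}), and on
$\T^3$ by Alp\"oge, Buckmaster and Coiculescu~\cite{ABC}. Those constructions
amplify a sequence of oscillatory layers, and the Helmholtz operator is absent
from them. We do not use them. In our solutions the Helmholtz operator is
uniformly elliptic up to the singular time, and it dominates the dynamics of
the core.

Our passage from a profile to a finite energy solution follows a known strategy.
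One shows that the linearization decays up to a compact perturbation, and then
selects the finitely many remaining modes by a topological argument. This was
done for compressible implosion by Merle, Rapha\"el, Rodnianski and
Szeftel~\cite{MRRS}, and without radial symmetry in~\cite{CGSS}. Placing a lower
dimensional singularity along a ring is an idea found in
Rapha\"el~\cite{Raphael} and Chen~\cite{Chen}. The new ingredients are the
collapsing vortex itself and the proof that its exponent $\mu$ can be taken close
to $1$. For such exponents, unweighted $L^2$ estimates suffice to control the
nonlocal pressure.

\subsection{Outline of the paper}

Section~\ref{material} reviews the material description of the model and
estimates its acceleration. Section~\ref{profile} constructs an exact
self-similar solution of the planar small scale equations by shooting.
Section~\ref{linear} analyzes the linearization about it. Section~\ref{full}
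restores the remaining inertia and the curvature of the ring, and proves the
theorem. Section~\ref{conclusions} gives our conclusions.

\section{Review of the material description}\label{material}

\subsection{The Euler--Lagrange equations}

Let $X(a,t)$ be an orientation preserving diffeomorphism of $\Omega$ taking
labels to positions. Set
\[
J=\det\nabla X,\qquad B=\cof\nabla X=J(\nabla X)^{-T}.
\]
We require $J_t=0$, but we allow $J$ to depend on $a$. Define
\begin{equation}\label{dictionary}
u\circ X=X_t,\qquad C\circ X=\alpha^2J^{-1}\nabla X\,\nabla X^T,\qquad
p\circ X=\alpha^2P .
\end{equation}
Then $\dv u=0$, and $C$ obeys its equation in (\ref{LMM}). A change of variables
in the Dirichlet form of $C$ gives $v\circ X=X_t-\alpha^2J^{-1}\Delta X_t$. As
in~\cite{Holm}, the motion equation therefore becomes
\begin{equation}\label{EL}
\boxed{\ \alpha^{-2}JX_{tt}-\Delta X_{tt}+B\nabla P=0,\qquad J_t=0.\ }
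\end{equation}
Conversely, suppose that a smooth solution of (\ref{LMM}) has data of the form
(\ref{dictionary}). Composing its flow with the initial map $X$ gives a solution
of (\ref{EL}). We shall often use the Piola identities $B\nabla P=\dv(PB)$ and
$B:\nabla Y=\dv(B^TY)$.

\subsection{The elliptic problem for the acceleration}

Since $J_{tt}=B:\nabla X_{tt}+B_t:\nabla X_t$, the acceleration $Y=X_{tt}$
solves
\begin{equation}\label{stokes}
\alpha^{-2}JY-\Delta Y+B\nabla P=g_1,\qquad B:\nabla Y=g_2,
\end{equation}
with $g_1=0$ and $g_2=-B_t:\nabla X_t=-\dv(B_t^TX_t)$.

We need estimates that are uniform in a length $\ell\in(0,1]$. Let $m\ge4$ be an
integer, to be fixed in Section~\ref{linear}. Write $\|\cdot\|_q$ for the $L^q$
norm, and set
\begin{gather*}
|g|_\ell=\|g\|_2+\ell^m\|\nabla^mg\|_2,\qquad
\|Y\|_+=|Y|_\ell+|\nabla Y|_\ell,\\
\|g\|_-=\|g\|_{H^{-1}}+\ell^m\|\nabla^{m-1}g\|_2,\qquad
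[A]=\sup_a\|A(a+\ell\,\cdot)\|_{H^m(D_1)},
\end{gather*}
where $D_r$ is the ball of radius $r$. Rescaling, interpolation and the algebra
property of $H^m(D_1)$ give
\begin{gather}
[AA']\lesssim[A][A'],\qquad |Ag|_\ell\lesssim[A]\,|g|_\ell,\qquad
\|\nabla g\|_-\lesssim|g|_\ell,\label{products}\\
[A]\lesssim\|A\|_\infty+\ell^{m-3/2}\|\nabla^mA\|_2,\qquad
\|g\|_q\lesssim\ell^{3/q-3/2}|g|_\ell\quad(2\le q\le\infty).\label{sobolev}
\end{gather}
We call $A$ a {\bfi bounded multiplier} if $[A]\lesssim1$. The space
$\dot H^{-1}$ consists of the divergences of $L^2$ fields. Its elements satisfy
$\|g\|_{\dot H^{-1}}\lesssim\|g\|_1+\|g\|_2$.

\paragraph{Lemma 1.}
{\it Let $X-{\rm id}\in H^{m+1}$, $[\nabla X]\le K$ and $J\ge1/K$. For
$g_1\in H^{m-1}$ and $g_2\in H^m\cap\dot H^{-1}$, system (\ref{stokes}) has a
unique solution $(Y,\nabla P)\in H^{m+1}\times H^{m-1}$, and
\[
\|Y\|_+\lesssim\|g_1\|_-+|g_2|_\ell+\|g_2\|_{\dot H^{-1}} .
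\]
The constant depends only on $K$, $m$ and $\alpha$.}

\paragraph{Proof.}
The map $X$ is a proper local diffeomorphism of degree one, so it is a
diffeomorphism, with bi-Lipschitz constant controlled by $K$. By the Piola
identity, $\tilde g=(g_2/J)\circ X^{-1}$ is bounded in $L^2\cap\dot H^{-1}$ by
the same norm of $g_2$. Thus $(\nabla\Delta^{-1}\tilde g)\circ X$ satisfies the
constraint and is bounded in $H^1$. The Lax--Milgram lemma on
$\{Y\in H^1:B:\nabla Y=0\}$ gives a unique weak solution, with
\[
\|Y\|_{H^1}\lesssim\|g_1\|_{H^{-1}}+\|g_2\|_2+\|g_2\|_{\dot H^{-1}} .
\]
De Rham's theorem in the position variables supplies $P$.

For regularity we use the standard interior estimate for systems of Stokes type
(cf.~\cite{GM}). If $-\Delta Y+B\nabla P=g_1$ and $B:\nabla Y=g_2$ on $D_2$, in
two or three dimensions, and the cofactor matrix $B$ and its inverse are bounded
in $H^m(D_2)$, then
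\begin{equation}\label{interior}
\begin{split}
&\|\nabla Y\|_{H^m(D_1)}+\|\nabla P\|_{H^{m-1}(D_1)}\\
&\qquad\lesssim
\|\nabla Y\|_{L^2(D_2)}+\|g_1\|_{H^{m-1}(D_2)}+\|g_2\|_{H^m(D_2)} .
\end{split}
\end{equation}
(Ne\v{c}as' inequality controls $P$ modulo constants. One then applies
Caccioppoli's inequality to successive derivatives, using that $\nabla B$
multiplies $H^n$ for $n<m$.) Move $\alpha^{-2}JY$ to the right side, rescale
(\ref{interior}) to balls of radius $\ell$, and sum over a covering. The term
$JY$ is absorbed by interpolation, and
$\ell^{n+1}\|\nabla^ng_1\|_2\lesssim\|g_1\|_-$ for $n<m$. \qed

\paragraph{Lemma 2.}
{\it Initial data with $(X-{\rm id},X_t)$ in every $H^n$, $J>0$ and $J_t=0$
determine a unique smooth solution of (\ref{EL}). It depends continuously on the
data in $H^{m+1}$, retains their Euclidean symmetries, and continues as long as
$(X-{\rm id},X_t)$ is bounded in $H^{m+1}$.}

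\paragraph{Proof.}
We argue as Ebin and Marsden do~\cite{EM}. The operator in (\ref{stokes}) is an
isomorphism between the spaces in Lemma 1, and it depends polynomially on
$X-{\rm id}\in H^{m+1}$. Hence $X_{tt}=Y(X,X_t)$ is a smooth ordinary
differential equation on the open set $\{J>0\}$ in $H^{m+1}\times H^{m+1}$. It
gives $J_{tt}=0$, so $J_t=0$ persists. Lemma 1 with $\ell=1$ yields the
continuation criterion. The solution map is smooth and commutes with translations
of $(X-{\rm id},X_t)$. Differentiating with respect to the translation gives all
higher regularity. Symmetries persist by uniqueness. \qed

\section{A self-similar collapsing vortex}\label{profile}

At scales far below $\alpha$ the first term in (\ref{EL}) is of lower order. In
this section we omit it, take planar labels $b\in\R^2$, and solve
\begin{equation}\label{planar}
-\Delta X_{tt}+\cof(\nabla X)\nabla P=0,\qquad\det\nabla X=1 .
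\end{equation}

\subsection{The profile equations}

The vortex will be built from a solution of the {\bfi profile equations}
\begin{equation}\label{ode}
\boxed{\ h'=j-k,\qquad j'+\mu j=w^2h,\qquad k'+2k=h^2w,\qquad w=\beta-h,\ }
\end{equation}
where $\beta$ is a constant and the prime denotes $d/d\tau$.

\paragraph{Proposition 3.}
{\it Let $\frac34<\mu_0<1$. For every sufficiently large even integer $\kappa$
there is $\mu\in(\mu_0,1)$ such that (\ref{ode}), with
$\beta=\sqrt{\kappa(\kappa+\mu)}$, has a solution on $\R$ with $0<h<\beta$ and
$h'>0$. Near $\tau=-\infty$ it is a convergent power series in $e^{\kappa\tau}$
without constant term. As $\tau\to+\infty$,
\begin{equation}\label{decay}
w=O(e^{-\mu\tau}),\qquad w'+\mu w=O(e^{-2\mu\tau}),
\end{equation}
and all derivatives of these two quantities obey the same bounds.}

\paragraph{Proof.}
We shoot in $\mu\in[\mu_0,1]$ at fixed $\kappa$. The eigenvalues at
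$(h,j,k)=0$ are $\kappa$, $-\kappa-\mu$ and $-2$. Follow the branch of the
unstable curve on which $h>0$. It is analytic in $e^{\kappa\tau}$ and depends
continuously on $\mu$. Let $(-\infty,\tau_*)$ be the maximal interval on which
$h'>0$ and $w>0$. The third equation gives $k>0$ there, and also at $\tau_*$ if
this is finite. Differentiation yields the two identities
\begin{gather}
h''=hw(w-h)-\mu h'+(2-\mu)k,\label{hpp}\\
Q'+2Q=(1-\mu)(h'^2+h^2w^2),\qquad
Q=\tfrac12h'^2-\tfrac12h^2w^2+(2-\mu)kw .\label{Q}
\end{gather}

{\it Step 1: the initial part of the orbit.} As functions of $\beta\tau$, the
variables $(x,\tilde\jmath,\tilde k)=(h/\beta,j/\beta^2,k/\beta^2)$ satisfy
\[
\dot x=\tilde\jmath-\tilde k,\qquad
\dot{\tilde\jmath}=x(1-x)^2-\mu\beta^{-1}\tilde\jmath,\qquad
\dot{\tilde k}=x^2(1-x)-2\beta^{-1}\tilde k .
\]
At $\beta^{-1}=0$ the eigenvalues at the origin are $1,0,-1$, so the strong
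unstable curve depends continuously in $C^1$ on the parameters down to this
value. There it is explicit:
\[
\dot x=x(1-x),\qquad\tilde\jmath=x-\tfrac12x^2,\qquad\tilde k=\tfrac12x^2 .
\]
Consequently, for large $\kappa$ and all $\mu\in[\mu_0,1]$, there is
$\tau_1<\tau_*$ with
\begin{equation}\label{start}
h(\tau_1)=\tfrac34\beta,\qquad k(\tau_1)\le\beta^2,\qquad
\int_{\tau_1-1/\beta}^{\tau_1}h'^2\,d\tau\ge c\beta^3,
\end{equation}
where $c>0$ is absolute. Between $\tau_1$ and $\tau_*$ we have
\begin{equation}\label{sign}
2w-\mu h\le\tfrac12\beta-\tfrac9{16}\beta<0 .
\end{equation}

{\it Step 2: exits are transverse.} If $\tau_*<\infty$, then at $\tau_*$ either
\[
{\rm(I)}\quad w=0,\ h'>0,\qquad\hbox{or}\qquad
{\rm(II)}\quad w>0,\ h'=0,\ h''<0 .
\]
Indeed, $h'=0$ forces $h''\le0$, because $h'$ is positive before $\tau_*$. If
also $w=0$, then (\ref{hpp}) gives $h''=(2-\mu)k>0$, a contradiction. If $w>0$
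and $h'=h''=0$, then (\ref{hpp}) and (\ref{sign}) give
\[
h'''=(2-\mu)k'=hw(2w-\mu h)<0,
\]
so $h'$ would be negative just before $\tau_*$. Thus (I) and (II) define
disjoint, relatively open subsets of $[\mu_0,1]$.

{\it Step 3: orbits that never exit.} If $\tau_*=\infty$, then $h$ and $w$ have
limits $h_\infty$ and $w_\infty$. By (\ref{ode}), $j\to w_\infty^2h_\infty/\mu$
and $k\to h_\infty^2w_\infty/2$. The limit of $h'=j-k$ must vanish, so
(\ref{sign}) forces $w_\infty=0$. Hence $(w,j,k)\to0$. This equilibrium has
eigenvalues $-\mu$ and $-1\pm\sqrt{1+\beta^2}$. The slowest stable one is
$-\mu$, and none lies in $[-2\mu,-\mu)$. Variation of constants therefore gives
$(w,j,k)=z_0e^{-\mu\tau}+O(e^{-2\mu\tau})$ for a constant vector $z_0$. By the
equations, the expansion may be differentiated. This proves (\ref{decay}).

{\it Step 4: $\mu=1$ is of type} (II). Here (\ref{Q}) gives $Q\equiv0$, which
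excludes (I). It also gives $2k\le h^2w$, and so $k'\ge0$, before $\tau_*$. The
positive function $k$ cannot then tend to zero. By Step 3, $\tau_*$ is finite.

{\it Step 5: $\mu=\mu_0$ is of type} (I). On the interval
$I=[\tau_1,\min(\tau_*,\tau_1+1)]$, relations (\ref{Q}) and (\ref{start}) give
$Q\ge c_1\beta^3$, where $c_1>0$ depends only on $\mu_0$. The definition of $Q$
implies
\[
h'^2\ge2Q+\tfrac12h^2w^2-8k^2/h^2 .
\]
As long as $k\le2\beta^2$, the last term is at most $57\beta^2$ in size. For
large $\kappa$ we then have
\[
h'^2\ge c_1\beta^3+\tfrac12h^2w^2 .
\]
It follows that $k'\le h^2w\le\sqrt2\,hh'$, and so
$k\le(1+2^{-1/2})\beta^2<2\beta^2$. By continuity these bounds hold on all of
$I$. Therefore $h'>0$ on $I$, and the length of $I$ is at most
$(c_1\beta)^{-1/2}<1$. The orbit exits by (I).

Since $[\mu_0,1]$ is connected, some $\mu\in(\mu_0,1)$ is of neither type. For
this value $\tau_*=\infty$, and Step 3 applies. \qed

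\subsection{The planar motion}

Fix one such profile. From now on we place the singular time at $t=0$, and for
$t<0$ we write
\[
\ell=(-\mu t)^{1/\mu},\quad s=-\log\ell,\quad r=|b|,\quad y=b/\ell,\quad
\tau=\log|y|,\quad d=(\ell^2+r^2)^{1/2}.
\]
Then $dt=\ell^\mu ds$ and $\ell^\mu\partial_t=\partial_s+y\cdot\nabla_y$.
Identify $\R^2$ with $\mathbb C$, and define the {\bfi collapsing vortex}
\begin{equation}\label{vortex}
\bar X=e^{i\Theta}b,\qquad\Theta=\beta s-\int_{-\infty}^\tau h,\qquad
\omega=\Theta_t=\ell^{-\mu}w(\tau).
\end{equation}
This map preserves area. It is smooth at $b=0$ because $\kappa$ is even.

We verify (\ref{planar}). Let $\Delta_4=\partial_r^2+3r^{-1}\partial_r$, so that
$\Delta(gb)=b\,\Delta_4g$ for radial $g$. Then $\Delta\bar X_{tt}=n\bar X$,
where
\[
n=e^{-i\Theta}\Delta_4\big((i\omega_t-\omega^2)e^{i\Theta}\big),\qquad
{\rm Im}\,n=\Delta_4\omega_t-\Theta_r^2\omega_t-4\omega\omega_r\Theta_r
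-\omega^2\Delta_4\Theta .
\]
In terms of $G_0=-\Theta_r=h/r$, $G_1=\ell^{-\mu}j/r$ and $G_2=\ell^{-\mu}k/r$,
equations (\ref{ode}) read
\begin{equation}\label{radial}
-\omega_r=G_1-G_2,\qquad\partial_tG_1=\omega^2G_0,\qquad
(\partial_r+3/r)G_2=G_0^2\,\omega .
\end{equation}
Applying $\partial_t(\partial_r+3/r)$ to the first of these gives
${\rm Im}\,n=0$. For a radial pressure,
$\cof(\nabla\bar X)\nabla\bar P=r^{-1}\bar P_r\bar X$. Hence (\ref{planar})
holds with $\bar P=-\int_r^\infty r'n\,dr'$.

Since $\omega_t=\ell^{-2\mu}(w'+\mu w)$, the bounds (\ref{decay}) show that this
integral converges and that, for every order $\nu\ge0$,
\begin{equation}\label{symbols}
|\nabla^\nu\partial_t^i\bar X|\lesssim d^{\,1-i\mu-\nu}\quad(i=0,1,2),\qquad
|\nabla^\nu\bar P|\lesssim d^{-2\mu-\nu}.
\end{equation}
In particular, $\bar X$ is bi-Lipschitz uniformly in time.

\paragraph{Remark on the mechanism.}
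Where the twist $G_0$ is small, (\ref{radial}) reduces to
$\partial_t^2G_0=\omega^2G_0$, so a rotating core amplifies its own twist. The
second equation in (\ref{radial}) says that the twist carries angular momentum
inward. The shrinking core leaves behind a logarithmic spiral, since
$\Theta=-\beta\log r+O(1)$ for $r\ge\ell$. Such a spiral has bounded strain,
which is why the covariance does not degenerate.

\section{Linearized dynamics near the vortex}\label{linear}

\subsection{The linearized acceleration}

Regard $\bar F=\nabla\bar X$, $\bar V=\ell^\mu\nabla\bar X_t$,
$\bar A=\ell^{2\mu}\nabla\bar X_{tt}$ and $\bar\pi=\ell^{2\mu}\bar P$ as
functions of $(y,s)$. They are periodic in $s$ with period $S=2\pi/\beta$. With
$\jy=(1+|y|^2)^{1/2}$, their sizes are $1$, $\jy^{-\mu}$, $\jy^{-2\mu}$ and
$\jy^{-2\mu}$, and each $y$ derivative gains a factor $\jy^{-1}$.

Let $f=(\phi,\psi)$ be a perturbation of $(\bar F,\bar V)$, with no symmetry
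assumed. We linearize the motion equation in (\ref{planar}) together with
$(\det\nabla X)_{tt}=0$. In the plane, $\cof$ is linear and $\cof A:A'$ is
symmetric in $A$ and $A'$. The result is
\begin{equation}\label{lin}
\phi_s+y\cdot\nabla\phi=\psi,\qquad
\psi_s+y\cdot\nabla\psi+\mu\psi=\nabla Z,
\end{equation}
where $(\nabla Z,\pi)\in L^2(\R^2)$ is determined by
\begin{equation}\label{response}
\begin{gathered}
-\Delta Z+\dv(\pi\cof\bar F+G)=0,\qquad\cof\bar F:\nabla Z=g,\\
G=\bar\pi\cof\phi,\qquad g=-\cof\phi:\bar A-2\cof\bar V:\psi .
\end{gathered}
\end{equation}
Because $\mu>\frac34$, we may fix $\delta$ with $\mu-\frac14<\delta<2\mu-1$. Let
$\mathcal H$ be the Hilbert space of pairs of gradients of planar vector fields,
with norm
\[
\|f\|^2=\|\jy^{-1-\delta}\phi\|_2^2+\|\jy^{\mu-1-\delta}\psi\|_2^2
+\|\nabla^mf\|_2^2 .
\]
We also use the weaker norm
\[
\lo f=\|\jy^{-2\mu}\phi\|_2+\|\jy^{-\mu}\psi\|_2 .
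\]
Its weights are smaller by the decaying factor $\jy^{-(2\mu-1-\delta)}$. By
Rellich's theorem, bounded subsets of $\mathcal H$ are precompact in this norm.

\paragraph{Lemma 4.}
{\it For $f\in\mathcal H$, system (\ref{response}) has a unique solution
$(\nabla Z,\pi)\in L^2$. Uniformly in $s$,
\begin{equation}\label{K}
\|(\nabla Z,\pi)\|_2\lesssim\lo f,\qquad
\|\nabla^m(\nabla Z,\pi)\|_2\le c_0\|\nabla^mf\|_2+c_m\lo f,
\end{equation}
where $c_0$ does not depend on $m$. Moreover,
\begin{equation}\label{tail}
\sup_s\ \sup_{\|f\|\le1}\|(\nabla Z,\pi)\|_{H^m(|y|>R)}\longrightarrow0
\quad\hbox{as }R\to\infty .
\end{equation}}

\paragraph{Proof.}
The uniformly bi-Lipschitz change of variables (\ref{vortex}) turns
$\cof\bar F:\nabla Z$ into the ordinary divergence. This operator therefore has
a bounded right inverse from $L^2$ to $\dot H^1$. The usual variational argument
gives existence, uniqueness and the bound
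$\|(\nabla Z,\pi)\|_2\le c\|(G,g)\|_2\lesssim\lo f$.

Apply the same bound to the differentiated system, using difference quotients to
justify it. Separate the terms in which a derivative falls on a coefficient. This
gives
\begin{align*}
\|\nabla^m(\nabla Z,\pi)\|_2&\le c\|\nabla^m(G,g)\|_2
+c_m\|(\nabla Z,\pi)\|_{H^{m-1}},\\
\|\nabla^m(G,g)\|_2&\le c\|\nabla^mf\|_2+c_m\sum_{\nu<m}\lo{\nabla^\nu f},
\end{align*}
with $c$ independent of $m$. The $H^{m-1}$ term is absorbed by interpolation.
Interpolation on unit squares also gives
$\lo{\nabla^\nu f}\le\epsilon\|\nabla^mf\|_2+c_{m,\epsilon}\lo f$ for $\nu<m$.
This proves (\ref{K}).

As $s$ varies over a period and $f$ over the unit ball, $(\nabla Z,\pi)$ ranges
over a precompact subset of $L^2$, by the first bound in (\ref{K}). Its $L^2$
tails thus tend to zero uniformly. So do the $H^m$ tails of $(G,g)$, by the decay
of the coefficients. Summing (\ref{interior}) over unit discs proves
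(\ref{tail}). \qed

\medskip
We now fix an integer $m\ge c_0+4$. The left sides of (\ref{lin}) generate a
strongly continuous dilation group on $\mathcal H$. The right sides are bounded
operators that depend continuously on $s$. Hence (\ref{lin}) has a propagator
$\mathcal P(s,s')$ on $\mathcal H$, and
$\mathcal P(s+S,s'+S)=\mathcal P(s,s')$.

\subsection{Decay modulo finitely many modes}

\paragraph{Lemma 5.}
{\it In the region $|\lambda|>e^{-\delta S}$, the spectrum of $\mathcal P(S,0)$
consists of isolated eigenvalues of finite algebraic multiplicity.}

\paragraph{Proof.}
Integration by parts gives
\[
-\int\jy^{2\gamma}\phi:(y\cdot\nabla\phi)\,dy
=(1+\gamma)\|\jy^\gamma\phi\|_2^2-\gamma\|\jy^{\gamma-1}\phi\|_2^2 .
\]
Use $\gamma=-1-\delta$ for $\phi$ and $\gamma=\mu-1-\delta$ for $\psi$. After the
term $\mu\psi$ is included, the leading coefficient is $-\delta$ in both cases.
All other terms in these weighted estimates are $O(\lo f\|f\|)$.

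On $m$th derivatives the dilation contributes the coefficient $1-m$. By
(\ref{K}),
\[
\frac12\frac d{ds}\|\nabla^mf\|_2^2\le(2+c_0-m)\|\nabla^mf\|_2^2+c_m\lo f\|f\| .
\]
Adding these estimates and integrating, we obtain
\[
\|\mathcal P(S,0)f\|\le e^{-\delta S}\|f\|+c\int_0^S\lo{\mathcal P(s,0)f}\,ds .
\]
By dominated convergence, the integral tends to zero along weakly null sequences.
For $|\lambda|>e^{-\delta S}$, the operator $\lambda-\mathcal P(S,0)$ therefore
has closed range and finite dimensional kernel. Its index is constant on this
connected region, and it is invertible for large $|\lambda|$. The analytic
Fredholm theorem gives the conclusion; see \cite[Ch.~IV, \S5]{Kato}. \qed

\medskip
Fix $\sigma$ such that
\begin{equation}\label{exponents}
\tfrac12<\mu-\tfrac14<\sigma<\delta<2\mu-1
\end{equation}
and such that $L=e^{\sigma S}\mathcal P(S,0)$ has no spectrum on the unit circle.
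Let $\Pi$ be the real spectral projection of $L$ for $|\lambda|>1$. Its range
$\mathcal U$ is finite dimensional. Choose $\theta<1$ and an equivalent norm
$|\cdot|$ on $\mathcal H$ in which both $L|_{\ker\Pi}$ and
$(L|_{\mathcal U})^{-1}$ have norm at most $\theta$.

\subsection{Incompressibility of the remaining modes}

We must be able to adjust the modes in $\mathcal U$ using divergence free
initial velocities. The linearization of the condition $J_t=0$ is
\[
\mathcal Df:=\cof\bar F:\psi+\cof\bar V:\phi=0 .
\]

\paragraph{Lemma 6.}
{\it There is a finite dimensional space $\mathcal E$ of pairs
$(\nabla\zeta_0,\nabla\zeta_1)$, with $\zeta_0,\zeta_1\in C_c^\infty(\R^2)$, such
that $\mathcal D=0$ on $\mathcal E$ at $s=0$ and $\Pi:\mathcal E\to\mathcal U$ is
an isomorphism.}

\paragraph{Proof.}
The constraint in (\ref{response}) implies that solutions of (\ref{lin}) satisfy
\[
(\partial_s+y\cdot\nabla+\mu)\mathcal Df=0 .
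\]
Hence $\||y|^{\mu-1-\delta}\mathcal Df\|_2$ decays exactly like $e^{-\delta s}$.
This quantity is $O(\|f\|)$, because $f$ is locally bounded and $\delta<\mu$. Any
$f\in\mathcal U$ can be written as $\mathcal P(nS,0)f_n$ with
$\|f_n\|\lesssim e^{\sigma nS}\|f\|$. Since $\sigma<\delta$, letting $n\to\infty$
gives $\mathcal Df=0$.

It remains to approximate such an $f=(\nabla\zeta_0,\nabla\zeta_1)$ by smooth
compactly supported pairs in $\ker\mathcal D$. Close approximations to a basis of
$\mathcal U$ will then span a suitable $\mathcal E$. By the Piola identity,
$\mathcal Df=0$ means that
\begin{equation}\label{stream}
(\cof\bar F)^T\zeta_1+(\cof\bar V)^T\zeta_0=\nabla^\perp\Sigma
\end{equation}
for some function $\Sigma$. The planar Hardy inequality
$\|\jy^{\gamma-1}g\|_2\lesssim\|\jy^\gamma\nabla g\|_2+\|g\|_{L^2(D_1)}$, valid
for $\gamma<0$, shows that
\begin{equation}\label{hardy}
\jy^{-2-\delta}\zeta_0,\quad\jy^{\mu-2-\delta}\zeta_1,\quad
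\jy^{\mu-2-\delta}\nabla\Sigma,\quad\jy^{\mu-3-\delta}\Sigma\ \in L^2 .
\end{equation}
Let $\eta_R$ be a standard cutoff at radius $R$. Replace $\zeta_0$ and $\Sigma$
by $\eta_R\zeta_0$ and $\eta_R\Sigma$, and solve (\ref{stream}) for the new
$\zeta_1$. It equals $\eta_R\zeta_1+\Sigma\bar F\nabla^\perp\eta_R$. By
(\ref{hardy}), the new pair converges to $f$ in the weighted $L^2$ norms as
$R\to\infty$.

For the highest derivatives, use interpolation on the annulus
$\mathcal A_R=\{R<|y|<2R\}$. For $\nu\le m+1$ it gives
\[
R^{\nu-m-1}\|\nabla^\nu\zeta_i\|_{L^2(\mathcal A_R)}\lesssim
\|\nabla^{m+1}\zeta_i\|_{L^2(\mathcal A_R)}
+R^{-m-1}\|\zeta_i\|_{L^2(\mathcal A_R)}\longrightarrow0 .
\]
By (\ref{stream}), every term containing a derivative of $\eta_R$ is bounded by
these quantities or by $R^{-m-2}\|\Sigma\|_{L^2(\mathcal A_R)}$, which also tends
to zero. Finally, mollify $\eta_R\zeta_0\in H^{m+1}$ and
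$\eta_R\Sigma\in H^{m+2}$, and solve (\ref{stream}) once more. \qed

\section{Collapsing rings and columns in the full model}\label{full}

\subsection{Geometry of the vortex tube}

We treat both domains together. In $\R^3$, let $(\varrho,z)$ be cylindrical
coordinates, put $b=(\varrho-1,z)$ and $\iota=1$, and consider axisymmetric
motions without swirl. In $\T^3$, put $b=(a_1,a_2)$ and $\iota=0$, and consider
horizontal motions independent of $a_3$. Both classes are preserved, by Lemma 2.

In the {\bfi tube} $|b|<\frac12$ we identify a symmetric map or vector field
with its cross section $(X^1,X^2)$. The planar and spatial versions of
$|\cdot|_\ell$ are equivalent there. With $F=\nabla_bX$ we have
\begin{equation}\label{block}
\nabla X=F\oplus\Lambda,\qquad\Lambda=\frac{1+\iota X^1}{1+\iota b^1},\qquad
J=\Lambda\det F,\qquad B=(\Lambda\cof F)\oplus\det F .
\end{equation}
For a field $g$ supported in the tube,
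\begin{equation}\label{gain}
\|g\|_-\lesssim|d^\mu g|_\ell .
\end{equation}
Indeed, since $\mu<1$, H\"older's and Sobolev's inequalities on each cross section
show that multiplication by $d^{-\mu}$ maps $H^1$ into $L^2$ of the tube,
uniformly in $\ell$. By duality this bounds the $H^{-1}$ norm. Also
$\ell^m\|\nabla^{m-1}g\|_2\lesssim\ell|g|_\ell\lesssim\ell^{1-\mu}|d^\mu g|_\ell$.

Let $\chi(b)$ be a radial cutoff, equal to $1$ for $|b|\le\frac14$ and supported
in $|b|<\frac13$. Put $\chi_1(b)=\chi(2b)$. Define $\hat X=e^{i\chi\Theta}b$ in
the tube and $\hat X={\rm id}$ outside it. As $\Theta$ is bounded where
$\nabla\chi\ne0$, this map obeys the bounds (\ref{symbols}) in the tube. For a
symmetric solution $X$ of (\ref{EL}), set
\begin{equation}\label{f}
W=X-\hat X,\qquad
f=(\phi,\psi)=\big(\nabla_b(\chi W),\ \ell^\mu\nabla_b(\chi W_t)\big)
\big|_{b=\ell y}\in\mathcal H .
\end{equation}

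\subsection{Comparison with the linearized acceleration}

The motion will start at a time $t_0$ at which $s=s_0$ is a large multiple of
$S$. Write $\ell_0=e^{-s_0}$ and
\[
\Gamma=\ell^{\,1-2\mu+\sigma},\qquad
N(Y)=\|Y\|_{W^{1,\infty}}+\ell^{m-3/2}\|\nabla^{m+1}Y\|_2 .
\]
For constants $M,M'\ge1$ we consider the bounds
\begin{gather}
\|f\|\le M\ell^\sigma,\label{B1}\\
N(W)\le M'\ell_0^{\sigma-1/2},\quad N(W_t)\le M'\ell^{\sigma-1/2-\mu},\quad
\|W_t\|_{H^1}+\|\nabla W_t\|_4\le M' .\label{B2}
\end{gather}
The norms in (\ref{B2}) are taken over all of $\Omega$. The notation $o(\cdot)$
refers to $\ell_0\to0$ at fixed $M$ and $M'$, uniformly in $\ell\le\ell_0$ and in
the solution. Constants implied by $\lesssim$ are independent of $M$ and $M'$
once $\ell_0$ is small. By (\ref{exponents}), any bounded quantity is
$o(\Gamma)$.

\paragraph{Lemma 7.}
{\it At any time when (\ref{B1}) and (\ref{B2}) hold,
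$\|W_{tt}\|_+\lesssim M\Gamma$. Moreover, $f$ satisfies (\ref{lin}) with an error
that is $o(\ell^\sigma)$ in $\mathcal H$.}

\paragraph{Proof.}
Since $\sigma>\frac12$, relations (\ref{sobolev}) and (\ref{B2}) give
$[W]+[\nabla W]=o(1)$. Thus Lemma 1 applies with a fixed $K$, and
$\Lambda^{\pm1}$ and $\nabla\Lambda$ are bounded multipliers in the tube.

{\it Step 1: an approximate acceleration.} Let $(Z,\pi)$ solve (\ref{response})
for the pair (\ref{f}). Set
\[
Y^\flat=\ell^{1-2\mu}Z(b/\ell),\qquad P^\flat=\ell^{-2\mu}\pi(b/\ell),
\]
with the additive constant chosen so that $Y^\flat$ has mean zero on
$|b|<\frac12$. By Lemma 4,
$|\nabla_bY^\flat|_\ell+|P^\flat|_\ell\lesssim M\Gamma$, and the contribution of
the region $|b|>\sqrt\ell$ to these planar norms is $o(\Gamma)$. Therefore, in
the tube,
\begin{equation}\label{flat}
|d^\mu\nabla_bY^\flat|_\ell+|d^\mu P^\flat|_\ell+|Y^\flat|_\ell=o(\Gamma).
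\end{equation}
For the last term we used
$\|Y^\flat\|_2\lesssim\|\nabla_bY^\flat\|_1\lesssim\|d^\mu\nabla_bY^\flat\|_2$
on the disc, together with
$\ell^m\|\nabla_b^mY^\flat\|_2\lesssim\ell|\nabla_bY^\flat|_\ell$.

Put $\tilde Y=\bar X_{tt}+Y^\flat$ and $\tilde P=\bar P+P^\flat$. By
(\ref{symbols}) and $\mu<1$, the same three norms of $(\bar X_{tt},\bar P)$ are
bounded. Hence (\ref{flat}) also holds for $(\tilde Y,\tilde P)$. We shall
compare $(X_{tt},P)$ with
\[
Y^*=\chi_1\tilde Y,\qquad P^*=\chi_1\tilde P/\Lambda .
\]
Near the support of $\chi_1$ we have $F=\bar F+\phi$ and
$F_t=\ell^{-\mu}(\bar V+\psi)$. There (\ref{planar}) and (\ref{response}) give
the exact planar identities
\begin{align}
-\Delta_b\tilde Y+\cof F\,\nabla_b\tilde P&=\dv_b(P^\flat\cof\phi),\label{id1}\\
\cof F:\nabla_b\tilde Y+2\det F_t
&=\cof\phi:\nabla_bY^\flat+2\det\nabla_bW_t .\label{id2}
\end{align}

{\it Step 2: the motion equation.} By (\ref{block}) and (\ref{id1}),
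\[
\alpha^{-2}JY^*-\Delta Y^*+B\nabla P^*=\dv(\chi_1P^\flat\cof\phi)+\mathcal R_1 .
\]
The remainder $\mathcal R_1$ collects the inertial, cutoff and curvature terms.
It is supported in the tube, and is a sum of bounded multipliers times
$\tilde Y$, $\nabla_b\tilde Y$ and $\tilde P$. So
$\|\mathcal R_1\|_-=o(\Gamma)$, by (\ref{gain}) and (\ref{flat}). The divergence
term has norm $\lesssim[\nabla W]\,|P^\flat|_\ell=o(\Gamma)$, by
(\ref{products}).

{\it Step 3: the constraint.} Let
\[
g_2=B:\nabla(Y^*-X_{tt})=B:\nabla Y^*+B_t:\nabla X_t .
\]
In the tube, $J_t=0$ gives $\cof F:F_t=-\Lambda^{-1}\Lambda_t\det F$, and hence
\[
B_t:\nabla X_t=2\Lambda\det F_t+2\Lambda_t\cof F:F_t
=2\Lambda\det F_t-2\Lambda^{-1}\Lambda_t^2\det F .
\]
Using (\ref{id2}) we find
\begin{gather*}
g_2=\chi_1\Lambda\cof\phi:\nabla_bY^\flat+\mathcal R_2+\mathcal R_3,\\
\mathcal R_3=2\chi_1\big(\Lambda\det\nabla_bW_t-\Lambda^{-1}\Lambda_t^2\det F\big)
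+(1-\chi_1)B_t:\nabla X_t,
\end{gather*}
where $\mathcal R_2$ is a bounded multiplier times $\tilde Y$. The first two
terms of $g_2$ are supported in the tube and are $o(\Gamma)$ in $|\cdot|_\ell$.

Now $\Lambda_t$ is the sum of an entry of $\nabla W_t$ and the bounded multiplier
$\iota\hat X^1_t/(1+\iota b^1)$. Also, $\nabla\hat X_t$ and its derivatives are
bounded on the support of $1-\chi_1$. Thus $\mathcal R_3$ is a quadratic
polynomial in $\nabla W_t$ whose coefficients are bounded multipliers, and its
terms of degree less than two are supported in the tube. The Moser product
inequality and (\ref{B2}) give
\begin{align*}
|\nabla W_t\otimes\nabla W_t|_\ell
&\lesssim\|\nabla W_t\|_4^2+\ell^m\|\nabla W_t\|_\infty\|\nabla^{m+1}W_t\|_2\\
&\le M'^2\big(1+\ell^{\sigma-1/2}\Gamma\big)=o(\Gamma).
\end{align*}
Furthermore, $|\nabla W_t|_\ell\lesssim M'$ and $\|\mathcal R_3\|_1\lesssim M'^2$.
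Altogether $|g_2|_\ell+\|g_2\|_1=o(\Gamma)$. Since $g_2$ is a divergence, it is
$o(\Gamma)$ in $\dot H^{-1}$ as well.

{\it Step 4: conclusion.} Lemma 1 now gives $\|X_{tt}-Y^*\|_+=o(\Gamma)$. The
field $\chi_1\bar X_{tt}-\hat X_{tt}$ is supported in
$\frac18\le|b|\le\frac13$ and has bounded derivatives. Hence
\[
\|W_{tt}-\chi_1Y^\flat\|_+=o(\Gamma),
\]
which proves the first assertion. With (\ref{flat}) and the tail bound in Step 1,
it also gives $|\nabla_b(\chi W_{tt})-\nabla_bY^\flat|_\ell=o(\Gamma)$ on the
whole plane. By its definition, $f$ satisfies (\ref{lin}) exactly with $\nabla Z$
replaced by $\ell^{2\mu}\nabla_b(\chi W_{tt})$. The difference is a gradient, of
size $\ell^{2\mu-1}o(\Gamma)=o(\ell^\sigma)$ in $H^m(dy)$. \qed

\subsection{Initial data}

Take $e=(\nabla\zeta_0,\nabla\zeta_1)\in\mathcal E$ with $|\Pi e|\le1$. Let
$\bar U(y)=\ell_0^{\mu-1}\bar X_t(\ell_0y,t_0)$. This field does not depend on the
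multiple $s_0$ of $S$, and $\nabla\bar U=\bar V$. At time $t_0$ define
\begin{equation}\label{data}
\begin{aligned}
X&=\hat X+\ell_0^{1+\sigma}\zeta_0(b/\ell_0),\qquad
X_t=(1+\iota X^1)^{-1}(\cof F)^{-T}\,\Xi,\\
\Xi&=\chi\omega\,b^\perp+\ell_0^{1-\mu+\sigma}
\big((\cof\bar F)^T\zeta_1+(\cof\nabla\zeta_0)^T\bar U\big)(b/\ell_0).
\end{aligned}
\end{equation}
Both $X-{\rm id}$ and $X_t$ are smooth and supported in the tube, and $J>0$ for
small $\ell_0$. The condition $\mathcal De=0$ gives $\dv_b\Xi=0$. By
(\ref{block}), $B^TX_t=\Xi/(1+\iota b^1)$, whose spatial divergence vanishes.
Thus $J_t=\dv(B^TX_t)=0$ exactly, and Lemma 2 applies.

Since $(\cof\nabla_b\hat X)^T\hat X_t=\chi\omega\,b^\perp$, expanding
(\ref{data}) gives
\[
W_t(t_0)=\ell_0^{1-\mu+\sigma}(\zeta_1+\rho)(b/\ell_0)+\mathcal R_0,\qquad
\mathcal R_0=\big((1+\iota\hat X^1)^{-1}-1\big)\hat X_t .
\]
Here $\rho$ is supported in a fixed compact set and is $o(1)$ in $C^{m+1}$. By
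(\ref{symbols}), $|\nabla^\nu\mathcal R_0|\lesssim d^{\,2-\mu-\nu}$. The
contribution of $\mathcal R_0$ to $\psi$ is therefore supported in
$|y|<1/\ell_0$, with $\nu$th derivatives $O(\ell_0\jy^{1-\mu-\nu})$. Its norm in
$\mathcal H$ is $O(\ell_0^\delta)=o(\ell_0^\sigma)$. Consequently,
\begin{equation}\label{f0}
f(s_0)=\ell_0^\sigma\big(e+o(1)\big).
\end{equation}
The same formulas show that (\ref{B2}) holds at $t_0$ with a constant independent
of $e$ and $\ell_0$.

\paragraph{Lemma 8.}
{\it Given $M$, there is $M'$ such that the following holds for all small
$\ell_0$. As long as $t<0$ and (\ref{B1}) holds, the solution with data
(\ref{data}) satisfies (\ref{B2}) and can be continued.}

\paragraph{Proof.}
Suppose that both sets of bounds hold on $[t_0,t]$. Lemma 7 and (\ref{sobolev})
give
\[
\|W_{tt}\|_{W^{1,q}}\lesssim M\ell^{\,\sigma-2\mu-1/2+3/q},\qquad
\|\nabla^{m+1}W_{tt}\|_2\lesssim M\ell^{\,1+\sigma-2\mu-m}.
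\]
Because $dt=\ell^\mu ds$, the time integral of $\ell^{\gamma-\mu}$ is
$O(\ell_0^\gamma)$ if $\gamma>0$, and $O(\ell^\gamma)$ if $\gamma<0$.

Integrate once. For $q=2$ and $q=4$ the exponents $\gamma$ are $\sigma-\mu+1$ and
$\sigma-\mu+\frac14$, both positive by (\ref{exponents}). This bounds
$\|W_t\|_{H^1}+\|\nabla W_t\|_4$. For $q=\infty$ and for the highest derivative,
the exponents are $\sigma-\mu-\frac12$ and $1+\sigma-\mu-m$, both negative. This
bounds $N(W_t)$. A second integration of these two estimates has exponents
$\sigma-\frac12>0$ and $1+\sigma-m<0$, and bounds $N(W)$.

We have recovered (\ref{B2}) with $cM$ in place of $M'$, where $c$ is independent
of $M'$. Take $M'=2cM$ and argue by continuity. The bounds control
$(X-{\rm id},X_t)$ in $H^{m+1}$ on bounded intervals of $s$, so Lemma 2 gives the
continuation. \qed

\subsection{Proof of the theorem}

{\it Step 1: iteration over periods.} Put $s_n=s_0+nS$ and
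$f_n=e^{\sigma s_n}f(s_n)$. We claim that $M$ can be fixed so that the following
holds for small $\ell_0$. If $|\Pi f_i|\le2$ for $0\le i\le n$, then the solution
exists and satisfies (\ref{B1}) and (\ref{B2}) up to $s_{n+1}$, and
\begin{equation}\label{step}
f_{n+1}=Lf_n+r_n,\qquad r_n=o(1)\quad\hbox{uniformly in $n$ and $e$.}
\end{equation}

Let $K_1=1+\sup|(1-\Pi)e|$, the supremum being over the admissible $e$. By
(\ref{f0}), $|(1-\Pi)f_0|\le K_1$. Suppose inductively that
$|(1-\Pi)f_n|\le K_1$. While (\ref{B1}) holds on $[s_n,s_{n+1}]$, Lemmas 7 and 8
and Duhamel's formula give
\[
f(s)=\mathcal P(s,s_n)f(s_n)+o(\ell^\sigma),\qquad
\|f(s)\|\le\big(c_2(K_1+2)+o(1)\big)\ell^\sigma,
\]
where $c_2$ depends only on the linear problem. With $M=c_2(K_1+2)+1$, the bound
(\ref{B1}) persists up to $s_{n+1}$, and (\ref{step}) follows. Finally,
$|(1-\Pi)f_{n+1}|\le\theta K_1+o(1)\le K_1$. This proves the claim.

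{\it Step 2: selection of the data.} Parametrize the data by $\upsilon=\Pi e$ in
the closed unit ball of $\mathcal U$. Let $\eta:[0,\infty)\to[0,1]$ be
continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$\vartheta_n=\prod_{i\le n}\eta(|\Pi f_i|)$, interpreted as zero once a factor
vanishes. Where $\vartheta_n>0$, Step 1 and Lemma 2 show that $f_{n+1}$ and $r_n$
are defined, bounded and continuous in $\upsilon$. By induction, $\vartheta_n$
and $\vartheta_nr_n$, extended by zero, are continuous on the whole ball.

The map
\[
\upsilon\longmapsto\upsilon-\Pi f_0-\sum_{i\ge0}\vartheta_iL^{-i-1}\Pi r_i
\]
is therefore continuous. It is uniformly $o(1)$, by (\ref{f0}), (\ref{step}) and
$\theta<1$. Brouwer's theorem gives a fixed point. At this point the formula
\[
\Pi f_n=-\sum_{i\ge n}\vartheta_iL^{n-i-1}\Pi r_i
\]
holds for $n=0$. If it holds up to the index $n$, then $|\Pi f_i|\le1$ for
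$i\le n$, so $\vartheta_n=1$, and (\ref{step}) gives the formula for $n+1$. Thus
$|\Pi f_n|\le1$ for all $n$. The corresponding solution is smooth on $[t_0,0)$
and satisfies (\ref{B1}) and (\ref{B2}) throughout.

{\it Step 3: Eulerian properties.} Define $(u,C)$ by (\ref{dictionary}), and
shift time so that the motion starts at $0$ and $T=-t_0$. Uniqueness follows from
Section~\ref{material}. By (\ref{symbols}) and (\ref{B2}), $\nabla X$ and its
inverse are bounded. So is $X_t$, because
$\|W_t\|_\infty\lesssim\|W_t\|_2+\|\nabla W_t\|_4$. This proves (i).

Let $x_c(t)$ be the position of the label $b=0$. By (\ref{B1}), the rescaled maps
\[
\ell^{-1}\big(X(\ell y)-X(0)\big),\qquad
\ell^{\mu-1}\big(X_t(\ell y)-X_t(0)\big)
\]
differ from those of $\bar X$ by $O(\ell^\sigma)$ in $C^2$ on compact sets. The
left side of (\ref{limit}) is the second map composed with the inverse of the
first. For $\bar X$ this composition is $w(\log|y|)y^\perp$, by (\ref{vortex}).
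This proves (iii).

The limit in (\ref{limit}) is not constant, and a core of radius $\ell$ has
volume comparable to $\ell^2$. All the lower bounds in (ii) follow. For the upper
bound, use $(\nabla u)\circ X=\nabla X_t(\nabla X)^{-1}$. By (\ref{symbols}) and
(\ref{B2}), this is $O(\ell^{-\mu})=O((T-t)^{-1})$. \qed

\section{Conclusions}\label{conclusions}

We have shown that the ideal LMM equations are not globally regular in $\R^3$,
$\T^3$ or $\T^2$, for any ambient fluctuation length $\alpha>0$. The singularity
comes from the advection of the covariance. In material variables the Helmholtz
operator is frozen, and differential rotation then carries angular momentum
toward the center of a vortex. The core shrinks to zero radius in finite time,
with vorticity asymptotic to $2\beta/(\mu(T-t))$ at its center, while the
covariance remains comparable to the identity. The outcome may be stated as
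follows.
\begin{quote}
{\it A uniformly elliptic dynamical Helmholtz operator keeps the gradient of the
transport velocity bounded in $L^2$. For no $q>2$ does it guarantee a bound in
$L^q$, even over finite times.}
\end{quote}

Our data are selected from a finite dimensional family, and their covariance is
anisotropic inside the vortex tube. We have not shown that the collapse is
stable, or that it occurs when $C_0$ is constant. The proof does not apply to the
viscous closure or to the Eulerian mean model of~\cite{Holm}.

\begin{thebibliography}{99}

\bibitem{Holm} D.D. Holm, Fluctuation effects on 3D Lagrangian mean and Eulerian
mean fluid motion, {\it Physica D} {\bf133} (1999) 215--269;
arXiv:chao-dyn/9903034.

\bibitem{OS} M. Oliver and S. Shkoller, The vortex blob method as a second-grade
non-Newtonian fluid, {\it Comm. Partial Differential Equations} {\bf26} (2001)
295--314.

\bibitem{FHT} C. Foias, D.D. Holm and E.S. Titi, The three dimensional viscous
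Camassa--Holm equations, and their relation to the Navier--Stokes equations and
turbulence theory, {\it J. Dynam. Differential Equations} {\bf14} (2002) 1--35.

\bibitem{MS} J.E. Marsden and S. Shkoller, The anisotropic averaged Euler
equations, arXiv:math/0005033. See also The anisotropic Lagrangian averaged Euler
and Navier--Stokes equations, {\it Arch. Ration. Mech. Anal.} {\bf166} (2003)
27--46.

\bibitem{Peirce} J. Peirce, Well-posedness of the three-dimensional Lagrangian
averaged Navier--Stokes equations, dissertation (2004), arXiv:math/0406205.

\bibitem{Zheng} F. Zheng, Finite-time blowup of the Euler equation without
forcing (an exposition of OpenAI's construction), arXiv:2610.02509.

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M.P. Coiculescu, Finite-time
singularity formation for the three-dimensional Euler equations,
arXiv:2611.26772.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the
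implosion of a three dimensional compressible fluid, arXiv:1912.11009.

\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi and G. Staffilani,
Non-radial implosion for compressible Euler and Navier--Stokes in $\T^3$ and
$\R^3$, arXiv:2310.05325.

\bibitem{Raphael} P. Rapha\"el, Existence and stability of a solution blowing up
on a sphere for an $L^2$-supercritical nonlinear Schr\"odinger equation,
{\it Duke Math. J.} {\bf134} (2006) 199--258.

\bibitem{Chen} J. Chen, Vorticity blowup in compressible Euler equations in
$\R^d$, $d\ge3$, preprint (2024).

\bibitem{GM} M. Giaquinta and G. Modica, Non linear systems of the type of the
stationary Navier--Stokes system, {\it J. Reine Angew. Math.} {\bf330} (1982)
173--214.

\bibitem{EM} D.G. Ebin and J.E. Marsden, Groups of diffeomorphisms and the motion
of an incompressible fluid, {\it Ann. of Math.} {\bf92} (1970) 102--163.

\bibitem{Kato} T. Kato, {\it Perturbation Theory for Linear Operators}, 2nd
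edition (Springer, Berlin, 1976).

\end{thebibliography}
\end{document}
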